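\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{prp}{Proposition}
\newtheorem{lem}[prp]{Lemma}
\newtheorem{thm}[prp]{Theorem}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Cond}{Cap}
\DeclareMathOperator{\Sub}{Sub}

\title{Uniform spanning trees on critical percolation clusters\\ and other resistance spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study uniform spanning trees of finite graphs whose rescaled effective resistance metrics converge to a compact metric space. We prove that the collection of all paths of the tree has a scaling limit, which depends only on the limit space. No assumption on volume growth, heat kernels or self-similarity is needed. In particular, the uniform spanning tree of a critical site percolation cluster on the triangular lattice has a quenched scaling limit. Its crossing branches do not converge to chordal $\mathrm{SLE}_\kappa$ for any $\kappa<8/3$, a range which contains the value suggested by simulations. The proof rests on an exact rule that lifts a spanning tree from a subset of the vertices to the whole graph, and on a bound for all the branches of a rooted forest at once.
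\end{abstract}

\section{Introduction}

This paper concerns scaling limits of uniform spanning trees on irregular fractal graphs. The main example is a large cluster of critical percolation in the plane.

The path joining two vertices in a uniform spanning tree is a loop-erased random walk, and Wilson's algorithm \cite{Wilson} builds the whole tree from such paths. One would therefore like to deduce the convergence of the tree from the information that gives the convergence of the walk. There are two obstacles. Loop erasure depends on exact intersections, which a limiting process need not record. Moreover the number of branches tends to infinity, and all of them have to be controlled simultaneously.

On $\mathbb Z^2$ the problem was formulated in \cite{ABNW,Schramm} and solved in \cite{LSW}; for $\mathbb Z^3$ see \cite{Kozma,ACHS}. On supercritical percolation clusters, the convergence of the loop-erased walk in two dimensions is due to Yadin and Yehudayoff \cite{YY}, and that of the wired tree in three dimensions to Cai, Croydon, Li and Shiraishi \cite{CCLS}. In all these cases the walk converges to ordinary Brownian motion.

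On the Sierpi\'nski gasket, Hattori and Mizuno \cite{HM} obtained a scaling limit by erasing loops on coarse vertex sets before fine ones, and Shinoda, Teufl and Wagner \cite{STW} treated the spanning tree. Both works use exact recursions. The work closest to ours is that of Cao \cite{Cao}. He showed that, for a Markov chain, erasing loops on a subset first does not change the law of the final loop erasure. He used this to construct a loop-erased path on local resistance spaces, and to prove convergence on Sierpi\'nski carpet graphs. His results concern a single path, regarded as a compact set.

For critical percolation, Daryaei and Rouhani \cite{DR} estimated the dimension of the loop-erased walk to be about $1.217$, and Daryaei \cite{Daryaei} found its statistics compatible with $\mathrm{SLE}_\kappa$ for $\kappa=1.732\pm0.016$. Recently {\DJ}ankovi\'c, Markering, Miller and Yuan \cite{DMMY} proved that the resistance metrics of critical clusters converge to the metric constructed in \cite{MY}. By a general theorem of Croydon \cite{Croydon}, convergence of resistance metrics and measures implies convergence of the random walks.

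We prove the counterpart of Croydon's theorem for spanning trees. If the rescaled resistance metrics of a sequence of finite graphs converge in the Gromov--Hausdorff sense, then so do their uniform spanning trees, as collections of curves (Theorem~\ref{t:main}). The two main ingredients hold on every finite network. Theorem~\ref{t:lift} extends the coarse-to-fine erasure of \cite{HM,Cao} from a path to an entire tree. Proposition~\ref{p:forest} gives a version of Schramm's finiteness theorem \cite{Schramm} that needs no bound on the growth of covering numbers. Together with \cite{DMMY}, we obtain the scaling limit on critical clusters (Theorem~\ref{t:perc}).

Section 2 contains the results on finite networks. In Section 3 we prove the limit theorem and apply it to percolation.

\section{Spanning trees on finite networks}

\subsection{Networks.}

The facts recalled here can be found in \cite{LP,Kigami}. A {\bf network} is a finite connected graph with vertex set $V$ and a conductance $c(x,y)>0$ on each edge. Its {\bf mesh} is the maximum of $1/c(x,y)$ over the edges. Put
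\[
\cE(f,g)=\sum_{\text{edges }xy}c(x,y)(f(x)-f(y))(g(x)-g(y)),\qquad \cE(f)=\cE(f,f),
\]
and, for disjoint $K,K'\subset V$,
\[
\Cond(K,K')=\min\{\cE(f):\ f=0\text{ on }K,\ f=1\text{ on }K'\}.
\]
The effective resistance $d(x,y)=1/\Cond(x,y)$, with $d(x,x)=0$, is a metric on $V$. The distance between neighbours is at most the mesh. A set $A\subset V$ is {\bf $\delta$-dense} if every vertex is within distance $\delta$ of a point of $A$.

Let $X$ be the random walk with transition probabilities $p(x,y)=c(x,y)/c(x)$, where $c(x)=\sum_yc(x,y)$, and let $H_A=\inf\{t\ge0:X_t\in A\}$. The Green function $g_A(x,y)$ is the expected number of visits to $y$ before $H_A$, starting from $x$, divided by $c(y)$. It satisfies
\begin{equation}\label{e:green}
g_A(x,y)\le g_A(x,x)\le\min_{a\in A}d(x,a),\qquad
g_z(x,y)=\tfrac12\bigl(d(z,x)+d(z,y)-d(x,y)\bigr).
\end{equation}
The {\bf trace} of the network on $A\subset V$ is the network on $A$ in which $c_A(a,b)$, for $a\ne b$, is $c(a)$ times the probability that the walk from $a$ first returns to $A$ at $b$. Its resistance metric is the restriction of $d$.

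The {\bf uniform spanning tree} $T$ is chosen with probability proportional to the product of the conductances of its edges. We write $T[x,y]$ for its path from $x$ to $y$, and $T_Z$ for the union of these paths over $x,y\in Z$.

For non-empty $A\subset V$, a {\bf forest rooted at $A$} is a map $f:V\setminus A\to V$ which sends each vertex to a neighbour and has no cycle. We call $f(v)$ the {\bf pointer} at $v$. The {\bf branch} from $v$ is the path $v,f(v),f(f(v)),\dots$ up to its arrival in $A$. Let $\nu_A$ be the law on forests proportional to $\prod_vp(v,f(v))$. For $A=\{r\}$ this is the law of $T$, oriented towards $r$.

Wilson's algorithm samples $\nu_A$ as follows. Start with $A$ and take the vertices in any fixed order. From each, run an independent walk until it hits the set built so far, and add its chronological loop erasure. In particular, $T[x,y]$ has the law of the loop-erased walk from $x$ to $y$. Also, given $T_Z$, the rest of $T$ has law $\nu_A$, where $A$ is the vertex set of $T_Z$.

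\subsection{Lifting a tree from a subset.}

Fix $r\in A\subset V$ and put $B=V\setminus A$. To {\bf run} a path on a configuration of pointers means to go through its steps in order, and at each step $(u,v)$ to reset the pointer at $u$ to $v$. We begin with a known consequence of the Markov chain tree theorem.

\begin{lem}\label{l:inv}
Let $f$ have law $\nu_A$. Run on it an independent walk started at $v\in V$ and stopped at $H_A$. The resulting configuration has law $\nu_A$.
\end{lem}

\begin{proof}
We may assume $v\in B$. An irreducible finite Markov chain drives a chain on spanning trees rooted at its current position: a step $(u,u')$ adds the edge $(u,u')$ and removes the edge leaving $u'$. The product of the transition probabilities along the edges is a stationary measure for this tree chain (\cite{AT}, \cite[Section 4.4]{LP}).

Apply this after identifying $A$ to one vertex $\partial$, keeping parallel edges distinct, and letting the chain jump from $\partial$ according to a strictly positive law $\alpha$ on $B$. The tree chain watched at its visits to $\partial$ has $\nu_A$ as a stationary law. This is the assertion for a starting point with law $\alpha$. Now let $\alpha$ tend to the point mass at $v$.
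\end{proof}

An {\bf excursion} from $a\in A$ is a path $w$ of at least one step, which starts at $a$, ends in $A$, and has all its other vertices in $B$. Let $p(w)$ be the product of the transition probabilities along it. A {\bf decorated tree} is a family $\bw=(w_a)_{a\in A\setminus\{r\}}$, where $w_a$ is an excursion from $a$, such that the map $\tau$ sending $a$ to the end of $w_a$ has no cycle (and in particular no fixed point).

We choose $\bw$ with probability proportional to $\prod_ap(w_a)$. Then $\tau$ is the uniform spanning tree of the trace on $A$, oriented towards $r$. Given $\tau$, the $w_a$ are independent excursions conditioned on their end points.

Fix a linear order on $A\setminus\{r\}$. The {\bf peeling order} $a_1,a_2,\dots$ of $\tau$ is defined as in the Pr\"ufer code: $a_i$ is the least vertex not yet listed all of whose children have been listed. Given a forest $f_0$ rooted at $A$, the {\bf lift} of $(\bw,f_0)$ is the configuration of pointers on $V\setminus\{r\}$ obtained by running $w_{a_1},w_{a_2},\dots$ on $f_0$.

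\begin{thm}\label{t:lift}
If $f_0$ has law $\nu_A$ and is independent of $\bw$, then the lift of $(\bw,f_0)$ is the uniform spanning tree of the whole network, oriented towards $r$.
\end{thm}

\begin{proof}
We construct $\bw$ and the tree together, by conditioning on one event. Take the following independent objects:
\begin{itemize}
\item a forest $f_0$ with law $\nu_A$;
\item for each $a\in A\setminus\{r\}$, a vertex $\xi(a)$ with law $p(a,\cdot)$;
\item for each $b\in B$, an infinite stack of independent cards with law $p(b,\cdot)$.
\end{itemize}
Place one chip at each $a\in A\setminus\{r\}$ and launch the chips one at a time. The chip from $a$ first moves to $\xi(a)$. At a vertex of $B$ it removes the top card and moves to the vertex shown there. It stops for good on arrival in $A$.

By the abelian property of stacks \cite{DF}, the number of cards removed at each vertex does not depend on the order of the launches. This holds for each realization of the stacks for which the chips stop, so it also applies to orders that depend on the realization. Hence the number $N(a)$ of chips that end at $a$ is independent of the order. So is the configuration $f$ obtained by running the trajectories on $f_0$. Indeed $f(a)=\xi(a)$, while $f(b)$ is the last card removed at $b$, or $f_0(b)$ if there is none.

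\emph{Step 1.} Launch the chips in a deterministic order. Given $\xi$, their trajectories after the first step are independent walks stopped at $H_A$. By Lemma~\ref{l:inv}, $f|_B$ has law $\nu_A$ and is independent of $\xi$. Therefore, conditioned on having no cycle, $f$ has law $\nu_{\{r\}}$.

\emph{Step 2.} Now use the following rule: launch the least unlaunched $a$ at which $N(a)$ chips have already arrived. The rule \emph{succeeds} if it launches all the chips. We claim that it succeeds if and only if $f$ has no cycle.

Suppose it succeeds. Then each chip ends at $r$ or at a vertex that is launched later. So if some chip has left $v$, then $f(v)$ is either $r$ or a vertex whose last departure is later than that of $v$. Such a $v$ cannot lie on a cycle. The other vertices keep their pointers from $f_0$, and so they contain no cycle either.

Suppose it stops with a non-empty set $U$ of unlaunched vertices. Each vertex of $U$ still awaits at least one chip, and only $|U|$ chips remain. Hence, when we launch the remaining chips, they all end in $U$. Let $W\supset U$ be the set of vertices from which these chips make a step. Then $r\notin W$ and $f(W)\subset W$, so $f$ has a cycle. This proves the claim.

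\emph{Step 3.} For a decorated tree $\bw$, let $E_\bw$ be the event that launching the chips in the peeling order of $\bw$ produces the trajectories $w_a$. It has probability $\prod_ap(w_a)$ and is independent of $f_0$. On $E_\bw$, $N(a)$ is the number of children of $a$. By induction on the launches, the rule of Step 2 then follows the peeling order, succeeds, and produces $\bw$.

Conversely, if the rule succeeds, the trajectories form a decorated tree $\bw$, the number of children of $a$ is $N(a)$, and the order used is the peeling order. Thus the event of success is the disjoint union of the events $E_\bw$.

Conditioned on success, $(\bw,f_0)$ therefore has the law in the statement, and $f$ is its lift. By Steps 1 and 2, $f$ has law $\nu_{\{r\}}$ under the same conditioning.
\end{proof}

Reversibility was not used, so the same theorem holds for the random arborescence of any finite irreducible Markov chain. We shall apply it in the following form.

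\begin{prp}\label{p:contain}
Let $r\in Z\subset A$. The uniform spanning tree $T$ and the decorated tree $\bw$ can be coupled so that every vertex of $T_Z$ other than $r$ lies on $w_a$ for some vertex $a\ne r$ of $\tau_Z$.
\end{prp}

\begin{proof}
Choose the linear order so that the points of $Z\setminus\{r\}$ are the largest, and let $T$ be the lift. The first vertex of $\tau_Z$ in the peeling order has no child in $\tau_Z$, so it belongs to $Z$. If a vertex outside $\tau_Z$ were unlisted at that moment, then it or one of its descendants would be eligible and smaller. Hence the excursions $w_a$ with $a\in\tau_Z\setminus\{r\}$ are run last.

Let $W$ be the set of vertices from which these excursions make a step. The final pointer at a vertex of $W$ is a step of one of them, so it leads into $W\cup\{r\}$. Since $Z\subset W\cup\{r\}$, all of $T_Z$ lies in $W\cup\{r\}$.
\end{proof}

\subsection{Branches of a rooted forest.}

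The next estimate controls all the branches starting in a set, however many vertices the set has. The proof runs Wilson's algorithm in an order chosen by an iteration of De Giorgi type.

\begin{prp}\label{p:forest}
Suppose that $A$ is $\delta$-dense and that the mesh is at most $\delta$. Then, for disjoint $K,K'\subset V$,
\[
\nu_A[\text{ the branch from some vertex of $K$ visits $K'$ }]\le128\,\delta\,\Cond(K,K').
\]
\end{prp}

\begin{proof}
We may assume that $K$ and $K'$ are non-empty. Let $\psi:V\to[0,1]$ be the minimizer in the definition of $\Cond(K,K')$, extended linearly along the edges. Fix $J\ge1$. Subdivide the edges where $\psi$ crosses one of the levels $2^{-1},\dots,2^{-J}$, sharing the resistance of an edge in proportion to length. By the series law, this changes neither $\cE(\psi)$ nor the joint law of the branches from the original vertices. In the new network $A$ is $2\delta$-dense, and no edge has its ends strictly on opposite sides of one of these levels. Put $K_j=\{\psi\le2^{-j}\}$.

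For a set $\Pi$ of vertices disjoint from $K'$, let
\[
h_\Pi(x)=P_x[\,H_{K'}\le H_{A\cup\Pi}\,].
\]
This function decreases as $\Pi$ grows. It minimizes the energy among the functions equal to $1$ on $K'$ and to $0$ on $(A\cup\Pi)\setminus K'$. If $x\notin A\cup\Pi\cup K'$ and $g=g_{A\cup\Pi\cup K'}$, then
\[
h_{\Pi\cup\{x\}}=h_\Pi-h_\Pi(x)\,\frac{g(x,\cdot)}{g(x,x)} .
\]
The two terms are orthogonal for $\cE$, and $\cE(g(x,\cdot))=g(x,x)\le2\delta$. Hence
\begin{equation}\label{e:gain}
\cE(h_{\Pi\cup\{x\}})-\cE(h_\Pi)\ge\frac{h_\Pi(x)^2}{2\delta}.
\end{equation}

Starting from the empty set, we enlarge $\Pi$ deterministically in stages $j=1,\dots,J$. In stage $j$, as long as some $x\in K_j$ has $h_\Pi(x)>8^{-j}$, we add such an $x$ to $\Pi$. We call the value of $h_\Pi(x)$ just before the addition the \emph{cost} of $x$.

Let $h$ and $h'$ be the functions $h_\Pi$ at the beginning and at the end of stage $j$. Then $h\le8^{1-j}$ on $K_{j-1}$. Let $\phi$ be $2^j\psi-1$ truncated to $[0,1]$. It equals $0$ on $K_j$ and $1$ on $K'$. So $h\phi$ has the boundary values required of $h'$, and $\cE(h')\le\cE(h\phi)$. Expanding edge by edge gives
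\[
\cE(h\phi)=\cE(h,h\phi^2)+\sum_{\text{edges }xy}c(x,y)\,h(x)h(y)\,(\phi(x)-\phi(y))^2 .
\]
The first term equals $\cE(h)$, because $h\phi^2-h$ vanishes on the set where the values of $h$ are prescribed, and $h$ is harmonic elsewhere. By the subdivision, an edge with $\phi(x)\ne\phi(y)$ has both ends in $K_{j-1}$. Therefore
\[
\cE(h')-\cE(h)\le64^{1-j}\,4^j\,\cE(\psi).
\]
Every cost in stage $j$ exceeds $8^{-j}$. By \eqref{e:gain}, the sum of these costs is at most
\[
8^j\cdot2\delta\cdot64^{1-j}\,4^j\,\cE(\psi)=128\cdot2^{-j}\,\delta\,\cE(\psi).
\]

Now run Wilson's algorithm from the points of $\Pi$, in the order in which they were added, and then from the points of $K$. The walk from a point of $\Pi$ is stopped no later than its arrival in $A$ or at an earlier point of $\Pi$. So it visits $K'$ with probability at most the cost of that point. Likewise, a walk from a point of $K\subset K_J$ visits $K'$ with probability at most $8^{-J}$. If none of these walks visits $K'$, then no branch from $K$ does. The probability in the statement is thus at most $128\,\delta\,\cE(\psi)+|K|\,8^{-J}$. Let $J\to\infty$.
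\end{proof}

\section{Scaling limit of the spanning trees}

\subsection{Paths in a compact metric space.}

Fix a compact metric space $(M,d)$. A {\bf network in $M$} is a network whose vertex set is a subset of $M$ and whose resistance metric is the restriction of $d$. A trace of a network in $M$ is again a network in $M$.

Let $N_M(s)$ be the least number of sets of diameter at most $s$ needed to cover $M$, and put
\[
\chi(s)=\frac{4N_M(s/4)^2}{s},\qquad b(s)=1+\diam(M)\,N_M(s/2)\,\chi(s/2).
\]
We only use that these numbers are finite and do not depend on the network.

For $s>0$, let $\sigma_0=0$ and $\sigma_{k+1}=\inf\{t>\sigma_k:d(X_t,X_{\sigma_k})\ge s\}$. The non-empty sets $[\sigma_k,\sigma_{k+1})\cap[0,H_r]$ are the {\bf $s$-blocks} of the walk stopped at $r$. Let $J_s$ be their number. During one block the walk stays in a set of diameter less than $2s$. Estimates of the following kind are standard for resistance metrics (see \cite{Kigami,Croydon}).

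\begin{prp}\label{p:basic}
The following hold for every network in $M$.
\begin{enumerate}
\item[(1)] If $d(K,K')\ge s$, then $\Cond(K,K')\le\chi(s)$.
\item[(2)] If $x\notin K'$, then $P_x[\,H_{K'}\le H_y\,]\le d(x,y)\Cond(x,K')$.
\item[(3)] $E_x[J_s]\le b(s)$.
\item[(4)] Suppose that the mesh is at most $s$, that $A$ is $\delta$-dense, and that $x,r\in A$. The probability that the walk from $x$ to $r$ contains an excursion from $A$ of diameter greater than $5s$ is at most $\delta\chi(s)b(s)$.
\end{enumerate}
\end{prp}

\begin{proof}
(1) Divide each of $K$ and $K'$ into at most $N_M(s/4)$ pieces of diameter at most $s/4$, and choose a point in each piece. Let $z\in K$ and $z'\in K'$ be chosen points, and let $L=d(z,z')\ge s$. By \eqref{e:green}, $g=g_z(z',\cdot)$ is $1$-Lipschitz with $g(z)=0$ and $g(z')=L$. Its energy is $L$. Let $f_{zz'}$ be $(g-s/4)/(L-s/2)$ truncated to $[0,1]$. This function is $0$ on the piece of $z$ and $1$ on the piece of $z'$, and its energy is at most $4/s$. Then $\min_z\max_{z'}f_{zz'}$ is $0$ on $K$ and $1$ on $K'$, and its energy is at most $\sum_{z,z'}\cE(f_{zz'})\le\chi(s)$.

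(2) Call $t$ a \emph{departure from $K$ to $K'$} if $X_t\in K$ and the walk then hits $K'$ before returning to $K$. Starting from $x$, the expected number of departures at times $t<H_y$ is
\begin{equation}\label{e:dep}
\sum_{z\in K}g_y(x,z)\,c(z)\,P_z[\text{ $X$ hits $K'$ before returning to $K$ }]\le d(x,y)\Cond(K,K').
\end{equation}
Take $K=\{x\}$.

(3) Divide $V$ into at most $N_M(s/2)$ pieces $S$ of diameter at most $s/2$, and put $S'=\{v\in V:d(v,S)\ge s/2\}$. If $X_{\sigma_k}\in S$ and $\sigma_{k+1}\le H_r$, then $[\sigma_k,\sigma_{k+1})$ contains a departure from $S$ to $S'$. Sum \eqref{e:dep} over the pieces and use (1).

(4) Call $k$ bad if $\sigma_{k+1}\le H_r$ and the walk avoids $A$ during $[\sigma_k,\sigma_{k+1})$. By (1) and (2), this has conditional probability at most $\delta\chi(s)$ given the walk up to time $\sigma_k$. By (3), the expected number of bad indices is at most $\delta\chi(s)b(s)$. If there are none, each excursion meets at most two blocks, and so has diameter at most $2s+s+2s$.
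\end{proof}

Following \cite{Schramm}, we say that a self-avoiding path or a tree has an {\bf $(\eta,\eps)$-quasi-loop} if it has two vertices at distance at most $\eta$ such that the path between them has diameter greater than $\eps$. Define
\[
q(\eta,\eps)=\sup P[\ T[x,r]\text{ has an $(\eta,\eps)$-quasi-loop }],
\]
where the supremum is over all networks in $M$ and all pairs of vertices $x,r$. There is no restriction on the mesh here. This matters because we shall apply the bound to traces.

\begin{prp}\label{p:quasi}
For every $\eps>0$, $q(\eta,\eps)\to0$ as $\eta\to0$.
\end{prp}

\begin{proof}
Let $\eta<\zeta<\eps/8$. Start $X$ at $x$, and let $\gamma^t$ be the loop erasure of $X[0,t]$. Then $\gamma=\gamma^{H_r}$ has the law of $T[x,r]$. Call a time $t$ \emph{critical} if $\gamma^t$ contains vertices $u$ and $y$, in this order, with
\[
d(u,X_t)\le\eta,\qquad d(y,X_t)>\eps/2 .
\]
Let $\theta_1$ be the first critical time. Given $\theta_l$, choose such a pair $(u_l,y_l)$ by a fixed rule, and let $e_l$ be the first time after $\theta_l$ at which $X$ hits the part of $\gamma^{\theta_l}$ from $x$ to $u_l$. Let $\theta_{l+1}$ be the first critical time that is at least $e_l$. These are stopping times.

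\emph{Step 1: a quasi-loop forces $\theta_l\le H_r<e_l$ for some $l$.} Let $v$ be the later of the two vertices of a quasi-loop of $\gamma$, and let $t$ be the last visit to $v$ in $[0,H_r]$. Then $\gamma^t$ is the part of $\gamma$ up to $v$, and the walk avoids it during $(t,H_r]$. The time $t$ is critical, so $\theta_l\le t<e_l$ for some $l$. The part of $\gamma^{\theta_l}$ up to $u_l$ is not hit during $[\theta_l,t]$, so it is still contained in $\gamma^t$. Hence $e_l>H_r$.

\emph{Step 2: at most $J^2$ indices satisfy $\theta_l\le H_r$, where $J=J_{\eps/16}$.} Suppose that $\theta_l,\dots,\theta_{l+k}$ lie in one $(\eps/16)$-block $I$, and put $\beta=\gamma^{\theta_l}$. For $t\in I$ with $t\ge\theta_l$, let $i(t)$ be the least index of a vertex of $\beta$ visited during $[\theta_l,t]$. Then $i(t)$ is non-increasing, $\beta(i(t))\in X(I)$, and $\gamma^t$ consists of $\beta[0,i(t)]$ followed by points of $X(I)$.

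For $l\le m\le l+k$, the vertex $y_m$ is at distance greater than $3\eps/8$ from $X(I)$. It therefore lies on $\beta$ before $\beta(i(\theta_m))$. If $m<l+k$, it lies after $\beta(i(\theta_{m+1}))$, because $u_m$ precedes $y_m$ and $e_m\le\theta_{m+1}$. So along $\beta$, any two of the vertices $y_m$ are separated by a point of $X(I)$.

The last visits to the vertices of $\beta$ during $[0,\theta_l]$ occur in the order of $\beta$. Since the range of a block has diameter less than $\eps/8$, the last visits to $y_l,\dots,y_{l+k}$ belong to distinct blocks. Thus $k+1\le J$, which proves the claim.

\emph{Step 3.} Suppose $d(X_{\theta_l},r)<\zeta$ for some $\theta_l\le H_r$. Then $d(u_l,r)<2\zeta$ and $d(y_l,r)>\eps/2-\zeta$. So after first coming within $2\zeta$ of $r$, the walk travels a distance of at least $\eps/8$ before hitting $r$. By Proposition~\ref{p:basic}(1) and (2), this has probability at most $2\zeta\chi(\eps/8)$.

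If instead $\theta_l\le H_r$ and $d(X_{\theta_l},r)\ge\zeta$, then by Proposition~\ref{p:basic}(2) the conditional probability of hitting $r$ before $u_l$ is at most $\eta/\zeta$. With Steps 1 and 2 and Markov's inequality, we obtain for every integer $L\ge1$
\[
q(\eta,\eps)\le\frac{b(\eps/16)}{L}+2\zeta\chi(\eps/8)+\frac{L^2\eta}{\zeta}.
\]
Let $\eta\to0$, then $\zeta\to0$ and $L\to\infty$.
\end{proof}

\subsection{The scaling limit.}

Embed $M$ isometrically in a separable Banach space, and interpolate discrete paths linearly. For continuous paths $\gamma,\gamma'$ defined on $[0,1]$, let
\[
\rho(\gamma,\gamma')=\inf_{\varphi,\varphi'}\ \sup_{0\le t\le1}\|\gamma(\varphi(t))-\gamma'(\varphi'(t))\|,
\]
where $\varphi,\varphi'$ range over the continuous non-decreasing surjections of $[0,1]$. After identifying paths at distance zero, we obtain the complete separable space of {\bf curves} (see \cite{AB}). The non-empty compact sets of curves form a complete separable space $\mathcal K$ under the Hausdorff metric. In the spirit of \cite{ABNW,Schramm}, we describe a spanning tree by the collection of all its paths,
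\[
\Gamma(T)=\{T[x,y]:\ x,y\in V\}\in\mathcal K .
\]

Proposition~\ref{p:contain} places the paths of $T$ near the tree $\tau$. The following deterministic lemma turns this into closeness as curves.

\begin{lem}\label{l:det}
Let $\eta\le\eps_1\le\eps$. Let $\tau$ be a tree with vertices in $M$ and no $(3\eta,\eps_1)$-quasi-loop. Let $\gamma=(v_0,\dots,v_l)$ be a self-avoiding path in $M$ with no $(4\eps_1,\eps)$-quasi-loop, whose ends $x,y$ are vertices of $\tau$. Suppose that $d(v_i,v_{i+1})\le\eta$ for all $i$, and that each $v_i$ is within $\eta$ of a vertex of $\tau$. Then $\rho(\gamma,\tau[x,y])\le8\eps$.
\end{lem}

\begin{proof}
Choose vertices $a_i$ of $\tau$ with $d(a_i,v_i)\le\eta$, $a_0=x$ and $a_l=y$. Since $d(a_i,a_{i+1})\le3\eta$, the path $\tau[a_i,a_{i+1}]$ has diameter at most $\eps_1$, and so stays within $2\eps_1$ of $v_i$. Let $\alpha$ be the concatenation of these paths. Then $\rho(\alpha,\gamma)\le3\eps_1$.

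Suppose that $\alpha$ visits the same vertex in its pieces number $i\le i'$. Then $d(v_i,v_{i'})\le4\eps_1$, so $(v_i,\dots,v_{i'})$ has diameter at most $\eps$. The part of $\alpha$ between the two visits therefore has diameter at most $5\eps$. Hence $\alpha$ is within $\rho$-distance $5\eps$ of its loop erasure. As $\alpha$ is a walk on a tree, this loop erasure is $\tau[x,y]$.
\end{proof}

\begin{prp}\label{p:approx}
For all $k\ge1$ and $\eps>0$ there is $\delta=\delta(M,k,\eps)>0$ with the following property. Take a network in $M$ of mesh at most $\delta$, a $\delta$-dense set $A$, and a non-empty set $Z\subset A$ with $|Z|\le k$. Then the uniform spanning trees $T$ of the network and $\tau$ of its trace on $A$ can be coupled so that
\[
P\Bigl[\ \max_{x,y\in Z}\rho(T[x,y],\tau[x,y])>8\eps\ \Bigr]\le\eps .
\]
\end{prp}

\begin{proof}
By Proposition~\ref{p:quasi} we can choose, in turn, $\eps_1\le\eps$, $\eta\le\eps_1$ and $\delta\le\eta/5$ such that each of
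\[
k^2q(4\eps_1,\eps),\qquad k^2q(3\eta,\eps_1),\qquad k\,\delta\,\chi(\eta/5)\,b(\eta/5)
\]
is at most $\eps/3$. Fix $r\in Z$ and use the coupling of Proposition~\ref{p:contain}.

The first quantity bounds the probability that some $T[x,y]$ with $x,y\in Z$ has a $(4\eps_1,\eps)$-quasi-loop. The second bounds the probability that $\tau_Z$ has a $(3\eta,\eps_1)$-quasi-loop, since any two vertices of $\tau_Z$ lie on a common path $\tau[x,y]$ with $x,y\in Z$.

For $x\in Z$, the path $\tau[x,r]$ and its excursions can be sampled as follows. Run the walk from $x$ to $r$, erase the loops from its sequence of visits to $A$, and keep the last excursion from each remaining vertex other than $r$. This gives the right law because, given the sequence of visits, the excursions are independent and conditioned only on their end points. By Proposition~\ref{p:basic}(4), the third quantity thus bounds the probability that some $w_a$ with $a\in\tau_Z$ has diameter greater than $\eta$.

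Outside these three events, every vertex of $T_Z$ is within $\eta$ of a vertex of $\tau_Z$. Lemma~\ref{l:det} then applies to $\tau_Z$ and each $T[x,y]$.
\end{proof}

A sequence of compact metric spaces converges to $F$ in the Gromov--Hausdorff sense if and only if all the spaces can be embedded isometrically in one compact space, in which they converge to $F$ in the Hausdorff metric. We state the main theorem in such an embedding. For graphs with unit conductances whose resistances are divided by $\lambda_n\to\infty$, the mesh is $1/\lambda_n$, so the assumption on the mesh holds automatically.

\begin{thm}\label{t:main}
Let $G_n$ be networks in a compact metric space $M$. Suppose that their meshes tend to $0$, and that their vertex sets $V_n$ converge in the Hausdorff metric to a compact set $F$. Let $T_n$ be the uniform spanning tree of $G_n$, and let $z^i_n\in V_n$ converge to $z^i$ for $i=1,\dots,m$. Then
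\[
\Bigl(\Gamma(T_n),\ \bigl(T_n[z_n^i,z_n^j]\bigr)_{i,j\le m}\Bigr)
\]
converges in law. The limit $(\Gamma,(\gamma^{ij}))$ consists of curves in $F$, and its law depends only on the metric space $(F,d)$ and the points $z^i$. Almost surely:
\begin{enumerate}
\item[(1)] each $\gamma^{ij}$ is a simple curve, or a single point if $z^i=z^j$;
\item[(2)] every $\gamma\in\Gamma$ is simple away from its ends, that is, if $s<t$ and $\gamma(s)=\gamma(t)$, then $\gamma$ is constant on one of $[0,s]$, $[s,t]$, $[t,1]$.
\end{enumerate}
\end{thm}

\begin{proof}
If $z^i=z^j$, then $\diam T_n[z_n^i,z_n^j]\to0$ in probability by Proposition~\ref{p:quasi}. Since $\rho(T[x,y],T[x',y])\le\diam T[x,x']$, we may assume that the $z^i$ are distinct. For each $a\in F$ choose $a_n\in V_n$ with $a_n\to a$, using the given sequences for the points $z^i$. For a finite set $A\subset F$ put $A_n=\{a_n:a\in A\}$. Fix $\eps>0$. The statements in Steps 1--3 are for all large $n$.

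\emph{Step 1: reduction to finitely many paths.} Choose $\delta_0>0$ with $128\,\delta_0N_M(\eps)\chi(\eps)\le\eps$. Choose a finite set $Z\subset F$ which contains the $z^i$ and is $\delta_0/2$-dense in $F$. Then $Z_n$ is $\delta_0$-dense in $V_n$. Condition on $(T_n)_{Z_n}$, so that the rest of $T_n$ is a random forest rooted at this subtree.

Divide $V_n$ into at most $N_M(\eps)$ pieces $K$ of diameter at most $\eps$. Apply Proposition~\ref{p:forest} to each of them, with $K'=\{v\in V_n:d(v,K)\ge\eps\}$. With probability at least $1-\eps$,
\begin{equation}\label{e:small}
\text{every branch from a vertex to $(T_n)_{Z_n}$ has diameter at most $4\eps$.}
\end{equation}
Let $\Sub(\gamma)$ be the compact set of all subcurves of $\gamma$, including the constant ones. The map $\gamma\mapsto\Sub(\gamma)$ is $1$-Lipschitz. On the event \eqref{e:small}, every path of $T_n$ is within $4\eps$ of a subcurve of some $T_n[x,y]$ with $x,y\in Z_n$. Conversely, each such subcurve is within the mesh of a path of $T_n$. So $\Gamma(T_n)$ is within Hausdorff distance $4\eps$ of $\bigcup_{x,y\in Z_n}\Sub(T_n[x,y])$.

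\emph{Step 2: reduction to a trace of fixed size.} Let $\delta=\delta(M,|Z|,\eps)$ be given by Proposition~\ref{p:approx}. Choose a finite set $A$ with $Z\subset A\subset F$ which is $\delta/2$-dense in $F$. Let $\tau_n$ be the uniform spanning tree of the trace of $G_n$ on $A_n$. By Step 1 and Proposition~\ref{p:approx}, there is a coupling in which, with probability at least $1-2\eps$, each coordinate of the random element in the theorem is within $12\eps$ of the corresponding coordinate of
\[
Y_n=\Bigl(\ \bigcup_{x,y\in Z_n}\Sub(\tau_n[x,y]),\ \bigl(\tau_n[z_n^i,z_n^j]\bigr)_{i,j\le m}\Bigr).
\]

\emph{Step 3: convergence.} Label $A_n$ by $A$ and fix $r\in A$. Let $L_n$ be the Laplacian matrix of the trace, with the row and the column of $r$ removed. Its inverse is the Green matrix, which by \eqref{e:green} converges to
\[
g(a,a')=\tfrac12\bigl(d(r,a)+d(r,a')-d(a,a')\bigr).
\]
The conductance between $a_n$ and $a'_n$ in the trace is at most $1/d(a_n,a'_n)$, so $L_n$ is bounded. Every limit point $L$ satisfies $Lg=I$. Hence $g$ is invertible and $L_n\to g^{-1}$, and all the conductances of the trace converge.

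By the matrix-tree theorem, the probability of a given labelled tree is the product of its conductances divided by $\det L_n$. So $\tau_n$ converges in law as a labelled tree. Since $a_n\to a$ for each $a\in A$, $Y_n$ converges in law.

The laws in the theorem are thus eventually within Prokhorov distance $12\eps$ of a convergent sequence. As $\eps$ is arbitrary, they form a Cauchy sequence, and they converge. The limiting curves lie in $F$ because the meshes tend to $0$.

For the same reason, the Banach space used for interpolation has no effect on the limit. Given two sequences with the same limit $(F,d,(z^i))$, glue their ambient spaces along $F$ and apply the convergence just proved to the sequence that alternates between them. This shows that the two limit laws agree.

\emph{Step 4: simplicity.} Let $O(\eta,\eps')$ be the open set of curves for which there are $s<t$ with
\[
\|\gamma(s)-\gamma(t)\|<\eta,\qquad\diam\gamma[s,t]>\eps'.
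\]
For large $n$, a path of $T_n$ in this set has a $(2\eta,\eps'/2)$-quasi-loop. Hence $P[\gamma^{ij}\in O(\eta,\eps')]\le q(2\eta,\eps'/2)$. Letting $\eta\to0$ and then $\eps'\to0$ gives (1).

For (2), require in addition that $\gamma[0,s]$ and $\gamma[t,1]$ have diameter greater than $\eps'$. The resulting set of curves is still open. Take $\eps<\eps'/5$ in Step 1. For large $n$ and on the event \eqref{e:small}, a path of $T_n$ in this set gives a $(2\eta,\eps'/2)$-quasi-loop of $(T_n)_{Z_n}$. So $\Gamma$ meets the set with probability at most $\eps+|Z|^2q(2\eta,\eps'/2)$. Let $\eta$, $\eps$ and $\eps'$ tend to $0$ in this order.
\end{proof}

We call $\Gamma$ the {\bf uniform spanning tree of $(F,d)$}.

\subsection{Critical percolation clusters.}

Let $Q$ be the rhombus with vertices $0$, $1$, $1+e^{i\pi/3}$ and $e^{i\pi/3}$. Consider critical site percolation in $Q$ on the triangular lattice of spacing $1/n$. Fix $k\ge1$, and let $C_n$ be the cluster, open or closed, with the $k$-th largest Euclidean diameter. Give its edges unit conductances. Let $R_n$ be its effective resistance and $\pi_n:C_n\to Q$ the inclusion.

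We use the following result of \cite[Theorem 1.1 and Corollary 1.2]{DMMY}. There are deterministic constants $\lambda_n\to\infty$, and deterministic multiples $\mu_n$ of the counting measure on $C_n$, such that
\[
(C_n,\ \lambda_n^{-1}R_n,\ \mu_n,\ \pi_n)\longrightarrow(C,\ d,\ \mu,\ \pi)
\]
in law in the Gromov--Hausdorff--Prokhorov-function topology. Here $C$ is a gasket of $\mathrm{CLE}_6$, viewed as a compact space under its resistance metric $d$. The measure $\mu$ is its canonical measure, and $\pi$ is its continuous projection to the plane.

By Skorokhod's theorem we may couple the environments so that this convergence is almost sure. Then, almost surely, the spaces can be embedded isometrically in a compact space in which $C_n\to C$ in the Hausdorff metric, $\mu_n\to\mu$ weakly, and $\pi_n(x_n)\to\pi(x)$ whenever $x_n\to x$.

\begin{thm}\label{t:perc}
In this coupling the following hold for almost every environment.
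\begin{enumerate}
\item[(1)] The collection of all paths of the uniform spanning tree of $C_n$, regarded as a compact set of planar curves, converges in law to $\{\pi\circ\gamma:\gamma\in\Gamma\}$, where $\Gamma$ is the uniform spanning tree of $(C,d)$.
\item[(2)] The loop-erased random walk on $C_n$ between two independent uniformly chosen sites converges in law, as a planar curve, to the image under $\pi$ of a random simple curve in $C$.
\end{enumerate}
In particular, the laws averaged over the environment converge.
\end{thm}

\begin{proof}
Give each edge conductance $\lambda_n$. This does not change the law of the tree. It makes $\lambda_n^{-1}R_n$ the resistance metric and $1/\lambda_n$ the mesh, so Theorem~\ref{t:main} applies.

By compactness, $|\pi_n(x)-\pi(y)|$ is uniformly small when $n$ is large and $x\in C_n$ is close to $y\in C$. Neighbouring sites are at Euclidean distance $1/n$. Hence convergence of paths, or of sets of paths, implies convergence of their planar images. This gives (1).

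For (2), the normalized measures $\mu_n$ converge weakly, so the two end points can be coupled to converge almost surely. Condition on them and apply Theorem~\ref{t:main} with $m=2$. The last assertion follows by bounded convergence.
\end{proof}

Finally we compare the branches with SLE. Condition on the existence of an open crossing from the left side of $Q$ to the right side. Choose by any rule a crossing cluster, and one of its sites on each of these two sides. Let $\gamma_n$ be the loop-erased random walk on the cluster between the two sites.

\begin{prp}\label{p:sle}
Let $z$ be the midpoint of the top side of $Q$. There is $c>0$ such that every subsequential limit $\gamma$ of $\gamma_n$, under the averaged law, satisfies
\[
P[\,\mathrm{dist}(z,\gamma)\le\eps\,]\ge c\,\eps^2
\]
for all small $\eps$. Consequently, for $0<\kappa<8/3$, $\gamma$ is not a chordal $\mathrm{SLE}_\kappa$ in $Q$, nor a mixture of such curves over their end points.
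\end{prp}

\begin{proof}
Let $Q_\eps$ be $Q$ with the disc of radius $\eps$ about $z$ removed. Map $Q$ conformally onto a rectangle $[0,L]\times[0,1]$, sending corners to corners. The map extends analytically across the top side near $z$, so the image of $Q\setminus Q_\eps$ has area at least $c_1\eps^2$. Using the Euclidean metric of the rectangle, the extremal distance between the left and right sides in $Q_\eps$ is at least $L^2/(L-c_1\eps^2)\ge L+c_1\eps^2$.

By Smirnov's theorem \cite{Smirnov}, the crossing probabilities of $Q$ and $Q_\eps$ converge to Cardy's formula. This is a smooth function of the extremal distance with strictly negative derivative. So, with limiting probability at least $c\,\eps^2$, there is an open crossing of $Q$ but none of $Q_\eps$. On this event $\gamma_n$ meets the disc. The set of curves within distance $\eps$ of $z$ is closed, so the bound passes to the limit.

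For $0<\kappa<8$, chordal $\mathrm{SLE}_\kappa$ from $0$ to $\infty$ in the half-plane comes within distance $\eps$ of the point $1$ with probability $O(\eps^{8/\kappa-1})$ \cite{AK}. By conformal invariance the same bound holds at $z$, uniformly in end points on the left and right sides of $Q$. For $\kappa<8/3$ the exponent is greater than $2$, which contradicts the lower bound.
\end{proof}

\section{Conclusion}

Gromov--Hausdorff convergence of the resistance metrics, with vanishing mesh, is enough for the convergence of uniform spanning trees as collections of curves. The lifting theorem reduces finitely many paths to a tree on a vertex set of bounded size, whose law is a continuous function of the resistances. The forest estimate then accounts for all the remaining paths.

On critical percolation clusters this gives a scaling limit whose conditional law is determined by the $\mathrm{CLE}_6$ gasket and its resistance metric. Crossing branches do not converge to chordal $\mathrm{SLE}_\kappa$ with the value $\kappa\approx1.732$ of \cite{Daryaei}. Our argument for this uses the boundary, and does not exclude variants of SLE with boundary force points.

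All curves have been taken modulo reparametrization. We do not prove the existence of a growth exponent on critical clusters, or the convergence of the tree in its own graph distance.

\end{document}
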